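\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bits}{\{0,1\}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\II}{\operatorname{I}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\icost}{\operatorname{icost}}
\newcommand{\MAJ}{\operatorname{MAJ}}
\newcommand{\Rdt}{\operatorname{R}^{\mathrm{dt}}}
\newcommand{\Rcc}{\operatorname{R}^{\mathrm{cc}}}
\newcommand{\eps}{\varepsilon}

\title{Almost Optimal Lower Bounds on the NIH Multi-Party Complexity\\
of All Problems Composed with a Constant-Size Gadget}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
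We prove an almost linear randomized query-to-communication lifting theorem
with a gadget of constant size in the number in the hand model. For every
$\delta>0$ there is a constant $k$ such that, for the $k$-party gadget
$g(x_1,\dots,x_k)=\MAJ_3(x_1\oplus\dots\oplus x_k)$ with three bits per
player, every partial function or relation $f$ satisfies
$\Rcc(f\circ g)=\Omega(\Rdt(f)^{1-\delta})$. The trivial upper bound is
$O(\Rdt(f))$. The same holds with majority replaced by any function whose
two fibers affinely span the cube. More generally, a protocol with $\ell$
messages and information cost $K$ can be simulated with
$O((K+1)(K+\ell)^\delta)$ queries. Up to the loss in the exponent, this
extends the direct sum argument behind the lower bounds for multi-party
disjointness from the outer function OR to every outer problem.
\end{abstract}

\section{Introduction}

In the \emph{number in the hand} (NIH) model, $k$ players each hold a
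private input and solve a common task by writing messages on a blackboard.
Many lower bounds in this model concern \emph{composed problems}. The inputs
are cut into $n$ blocks, a small function $g$, the \emph{gadget}, produces
one bit from each block, and the task is to solve an outer problem $f$ on
these $n$ bits. Set disjointness is the basic example: $f$ is OR and $g$ is
AND.

Information complexity handles this example very well. Bar-Yossef, Jayram,
Kumar, and Sivakumar~\cite{bjks} showed that a protocol for disjointness has
to pay for each of the $n$ copies of the gadget. After work of Chakrabarti,
Khot, and Sun~\cite{cks}, Gronemeier~\cite{gronemeier} determined the price
of one copy. He obtained the optimal bound $\Omega(n/k)$ under the unique
intersection promise; see also Jayram~\cite{jayram}. The direct sum step in
these proofs depends on a special feature of OR: at the all-zero input, every
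single coordinate decides the answer.

For a general outer problem the players need not pay for all $n$ copies.
They can run a randomized decision tree for $f$ and evaluate only the copies
that it queries. The general form of the direct sum question is whether they
can do much better. A negative answer is called a \emph{lifting theorem}.
The randomized lifting theorems of~\cite{gpw,cfkmp} need gadgets that grow
with $n$. It is a central open problem to prove one for a gadget of constant
size, as in disjointness~\cite{gpw,lmmpz,cmss}.

\subsection{Our Result}

We solve this problem in the NIH model with a constant number of players, up
to an arbitrarily small loss in the exponent.

\begin{definition}
A function $h\colon\bits^b\to\bits$ is \emph{spanning} if the affine hull
over $\mathbb F_2$ of each of $h^{-1}(0)$ and $h^{-1}(1)$ is all of
$\bits^b$. Its $k$-party gadget is
\[
   g_{h,k}(x_1,\dots,x_k)=h(x_1\oplus\dots\oplus x_k).
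\]
Let $f$ be a relation that assigns a set of correct outputs, from a finite
range, to each $z$ in some subset of $\bits^n$. In the problem
$f\circ g_{h,k}$, player $j$ holds $x_j\in(\bits^b)^n$. The players have to
solve $f$ on the string $z$ given by $z_i=g_{h,k}(x_{1,i},\dots,x_{k,i})$.
\end{definition}

The majority of three bits is spanning. Let $\Rdt_\eps$ denote randomized
decision tree depth, and let $\Rcc_\eps$ denote public-coin blackboard
communication complexity, both with worst-case error $\eps$.

\begin{theorem}\label{thm:main-1}
For every spanning $h$ there is a constant $c_h$ with the following
property. For all $k\ge c_h$, all $0\le\eps<\eps'<1$, all $n$, and all
relations $f$ on $n$ bits,
\[
   \Rdt_{\eps'}(f)
   =O\Bigl(\Rcc_\eps(f\circ g_{h,k})^{\,1+c_h(\log k)/k}\Bigr).
\]
The hidden constant depends only on $h$, $k$, and $\eps'-\eps$.
\end{theorem}

Conversely, $\Rcc_\eps(f\circ g_{h,k})\le kb\cdot\Rdt_\eps(f)$. Hence for
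every $\delta>0$ there is one fixed finite gadget $g$ such that all partial
Boolean functions $f$ satisfy
\[
   \Omega\bigl(\Rdt_{1/3}(f)^{1-\delta}\bigr)
   \le \Rcc_{1/3}(f\circ g)\le O\bigl(\Rdt_{1/3}(f)\bigr).
\]
Neither the gadget nor the bounds depend on $n$, and the interaction is
unrestricted. Theorem~\ref{thm:main-1} follows from a stronger result about
information cost, Theorem~\ref{thm:main-2}, which is stated in
Section~\ref{sec:main} after the necessary definitions.

Our result falls short of the strongest conceivable statement in two
respects. It does not cover two players, and for fixed $k$ the exponent is
not exactly $1$. In particular it does not subsume the sharp bound
of~\cite{gronemeier} for disjointness itself.

\subsection{Related Work}

Lifting originates with Raz and McKenzie~\cite{rm}. G\"o\"os, Pitassi, and
Watson~\cite{gpw} proved the first general randomized lifting theorem, for
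an index gadget of polynomial size. Chattopadhyay, Filmus, Koroth, Meir, and
Pitassi~\cite{cfkmp} reduced the input length of the gadget to
$\Theta(\log n)$ bits. Lovett, Meka, Mertz, Pitassi, and Zhang~\cite{lmmpz}
obtained smaller index gadgets for deterministic protocols. Beame and
Koroth~\cite{bk} showed that the pseudorandomness property behind such
proofs fails for very small index gadgets. All of these results concern two
players.

Constant-size gadgets are known to lift weaker measures, notably approximate
degree~\cite{sherstov} and critical block sensitivity~\cite{hn,gp}. For
partial functions these can be exponentially smaller than $\Rdt$. Recently
Sawettamalya~\cite{sawettamalya} proved a composition theorem in terms of
total influence, and Pabbaraju~\cite{pabbaraju} lifted a particular family
of unambiguous DNFs with a constant-size gadget. Constant size also suffices
if protocols are replaced by parity decision trees~\cite{cmss,bk,ps,bi}.
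For multi-party XOR functions, Yao~\cite{yao} gave a polynomial simulation of
deterministic four-party protocols by parity decision trees. Hosseini,
Lovett, and Yaroslavtsev~\cite{hly} simulated randomized one-way protocols by
linear sketches, using a number of players that is linear in $n$. We know of
no earlier almost linear randomized lifting theorem for general protocols in
which both the gadget and the number of players are fixed.

The outline of our simulation is that of~\cite{gpw}: keep the inputs
blockwise dense, and query a block when density fails on it. Blockwise
density, and the description of rectangles by nonnegative combinations of
subcubes, are due to G\"o\"os, Lovett, Meka, Watson, and
Zuckerman~\cite{glmwz}; see also~\cite{kmr}. Taking high powers of Fourier
coefficients by means of many players is the idea of~\cite{hly}. Our main
tool is an exact decomposition of sums of independent sources into subcubes
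under arbitrarily weak noise (Lemma~\ref{lem:subcubes}). We also replace the
density-restoring partition of~\cite{gpw} by a variational argument. As
in~\cite{gronemeier}, working directly with the Kullback--Leibler distance
avoids a loss that we could not afford.

\section{Preliminaries}

\subsection{Notation}

We fix a spanning function $h$ and write $B=\bits^b$. Expectations and norms
of functions on a cube $\bits^d$ refer to the uniform distribution. A
\emph{density} is a nonnegative function with expectation $1$. The
convolution of $A$ and $A'$ is $(A*A')(x)=\E_y A(y)A'(x\oplus y)$, and
$A^{*r}$ is the $r$-fold convolution of $A$. The Fourier coefficients are
$\widehat A(\xi)=\E_xA(x)(-1)^{\xi\cdot x}$. For $0\le\rho\le1$, the noise
operator $T_\rho$ multiplies $\widehat A(\xi)$ by $\rho^{|\xi|}$, where
$|\xi|$ is the Hamming weight. It is convolution with a product density.

Let $X$ have density $A$ on $B^U$, and let $S\subseteq U$. Then $A_S$ is the
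density of $X_S$. For $\alpha\in B^S$, we write $A^\alpha$ for the density of
$X_{U\setminus S}$ given $X_S=\alpha$. Taking marginals commutes with
convolution and with $T_\rho$, and it does not increase the maximum of a
density.

For $a\in\bits$ let $\varphi_a$ be the density of the uniform distribution
on $h^{-1}(a)$. For $z\in\bits^U$ and $s\in B^U$ let
$\varphi_z(s)=\prod_{i\in U}\varphi_{z_i}(s_i)$. Since $h$ is spanning, no
nontrivial character is constant on a fiber of $h$. Therefore
\begin{equation}\label{eq:bias}
   \rho_h:=\max_{a\in\bits,\ \xi\ne0}|\widehat{\varphi_a}(\xi)|<1 .
\end{equation}

\subsection{Information Theory}

We measure information in nats and refer to~\cite{ct} for the standard
facts. We write $\KL$ for the Kullback--Leibler distance and $\II(X:M)$ for
mutual information. The \emph{deficiency} $\Delta(A)=\E[A\ln A]\ge0$ of a
density $A$ is its Kullback--Leibler distance from the uniform distribution.

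\begin{lemma}\label{lem:info}
Let $X$ have density $A$ on $B^U$.
\begin{enumerate}
\item[(a)] For $S\subseteq U$ we have
  $\Delta(A)=\Delta(A_S)+\E_{\alpha\sim X_S}\Delta(A^\alpha)$.
\item[(b)] Conditioning $X$ on a random variable $M$ increases its
  deficiency by $\II(X:M)$ in expectation. For every distribution $\nu$ we
  have $\II(X:M)\le\E_{x\sim X}\KL((M|X=x)\,\|\,\nu)$.
\item[(c)] For $L>0$ we have $\Pr\{A(X)>e^L\}\le(\Delta(A)+1)/L$.
\end{enumerate}
\end{lemma}

Parts (a) and (b) follow from the chain rule and the nonnegativity of $\KL$.
Part (c) is Markov's inequality for the positive part of $\ln A(X)$, using
$A\ln A\ge-1$.

\subsection{Information Complexity}

A protocol is a finite sequence of messages from finite sets. The earlier
messages determine who speaks next, and the whole transcript determines the
output. Each message is drawn from a distribution that depends only on the
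earlier messages and the speaker's input. Every private-coin protocol has
this form, because a player may resample his coins given his input and the
transcript so far. Public coins are modeled as a first message that does not
depend on the inputs. We use the information cost of~\cite{cswy},
conditioned on the values of the gadgets.

\begin{definition}
For $z\in\bits^n$ let $\mu_z$ be the distribution of inputs with density
$\varphi_z(x_1\oplus\dots\oplus x_k)$. This is the uniform distribution on
the inputs whose gadget values are $z$. If $\mathbf X\sim\mu_z$ and
$\mathbf M$ is the transcript of the protocol $P$ on $\mathbf X$, then
$\icost(P;z)=\II(\mathbf X:\mathbf M)$.
\end{definition}

\section{The Information Complexity of Composed Problems}\label{sec:main}

Our main result says that the transcript of a protocol can be sampled with
hardly more queries than the protocol reveals information.

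\begin{theorem}\label{thm:main-2}
For every spanning $h$ there is a constant $c_h$ with the following
property. Let $k\ge c_h$, $0<\eps<1$, and $Z\subseteq\bits^n$. Let $P$ be a
$k$-party protocol with at most $\ell\ge1$ messages, of arbitrary lengths,
such that $\icost(P;z)\le K$ for all $z\in Z$. Then there is a randomized
decision tree of depth
\[
   O\bigl((K+1)\,(K+\ell)^{c_h(\log k)/k}\bigr)
\]
whose output on each $z\in Z$ has total variation distance at most $\eps$
from the transcript of $P$ under $\mu_z$. The hidden constant depends only
on $h$, $k$, and $\eps$.
\end{theorem}

A public-coin protocol with $c\ge1$ bits of communication has $\ell\le c+1$
and $K\le c$. So Theorem~\ref{thm:main-1} follows by sampling its transcript
to within distance $\eps'-\eps$ and returning the protocol's output. If
$c=0$, no queries are needed.

\subsection{Some Basic Observations}

\begin{definition}[\cite{glmwz}]
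A density $A$ on $B^U$ is \emph{$\eta$-dense} if
$\|A_S\|_\infty\le e^{\eta|S|}$ for all $S\subseteq U$. On a cube $\bits^d$
we use the same definition with single bits as blocks.
\end{definition}

\begin{observation}\label{obs:dense}
Marginals of an $\eta$-dense density are $\eta$-dense. An $\eta$-dense
density on $B^U$ is also $\eta$-dense as a density on $\bits^{b|U|}$.
\end{observation}

The second claim holds because $m$ bits meet at most $m$ blocks.

Density can be restored by fixing blocks, and every fixed block lowers the
deficiency by $\eta$. The partition used for this in~\cite{gpw} loses an
additive constant in each application. Our $\eta$ will be small, and we may
have to restore density once per query, so we need a version without any
loss.

\begin{lemma}\label{lem:restore}
Let $X_1,\dots,X_m$ be independent with densities $A_1,\dots,A_m$ on $B^U$,
and let $\eta>0$. Their joint distribution is a finite mixture of
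\emph{pieces} of the following kind. A piece is a product distribution with
a set $S\subseteq U$ on which all $X_j$ are constant, such that their
densities $A'_j$ on $U\setminus S$ are $\eta$-dense. Moreover, on average
over the pieces,
\[
   \E\Bigl[\eta|S|+\sum_j\Delta(A'_j)\Bigr]\le\sum_j\Delta(A_j).
\]
\end{lemma}

\begin{proof}
Drop the requirement of density for the moment, and call
$\eta|S|+\sum_j\Delta(A'_j)$ the cost of a piece. The pairs (distribution,
cost) form a compact subset of a finite-dimensional space, so their convex
hull is compact. Hence some finite mixture minimizes the average cost among
all mixtures equal to the given distribution. The trivial mixture with
$S=\emptyset$ shows that the minimum is at most $\sum_j\Delta(A_j)$.

Suppose that in some piece of positive weight the density $A=A'_j$ is not
$\eta$-dense. Then $a:=A_{S'}(\alpha)>e^{\eta|S'|}$ for some
$S'\subseteq U\setminus S$ and some $\alpha$. Let $A^\circ$ be the density on
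$B^{U\setminus S}$ obtained by conditioning $A$ on the value $\alpha$. For
small $s>0$ we can write $A=(1-s)A''+sA^\circ$ with a density $A''$. On the
support of $A^\circ$ we have $A=aA^\alpha$. Differentiating at $s=0$ gives
\begin{align*}
   (1-s)\Delta(A'')
   &=\Delta(A)-s\E[A^\circ\ln A]+O(s^2)\\
   &=\Delta(A)-s\bigl(\ln a+\Delta(A^\alpha)\bigr)+O(s^2).
\end{align*}
Split the piece accordingly. Split the part of weight $s$ further by the
values of the other $m-1$ variables on $S'$, and add $S'$ to its fixed set.
By Lemma~\ref{lem:info}(a), the average deficiencies of those variables do
not increase. So the average cost of the piece changes by at most
$s(\eta|S'|-\ln a)+O(s^2)$. This is negative for small $s$, a contradiction.
\end{proof}

\subsection{Main Idea of the Proof}

A decision tree can run the protocol on independent uniform inputs without
making any queries. Given the transcript, these inputs are still
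independent. The probability of the same transcript under $\mu_z$ differs by
the factor $\E\varphi_z(X_1\oplus\dots\oplus X_k)$. We would like this factor
to be close to $1$ for \emph{every} $z$.

By Lemma~\ref{lem:restore}, about $K/\eta$ queries suffice to keep all inputs
$\eta$-dense outside the queried blocks. We will show that each additional
group of a few dense inputs multiplies the distance from uniformity by
$O(\eta)$. With $J$ groups this distance drops from about $K$ to about
$K\eta^J$, so $\eta$ can be as large as $(K+\ell)^{-O(1/J)}$.

The reason for this contraction is that a slightly noisy sum of a few
arbitrary sources is a mixture of subcubes, whose codimension is proportional
to the deficiency of the sources. An $\eta$-dense source gives a subcube of
codimension $m$ at most $e^{\eta m}$ times its uniform probability. The noise
is supplied by~\eqref{eq:bias}. It has to be shared among the $J$ groups,
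which is why we must handle arbitrarily weak noise.

Finally, fixing a queried block can destroy the density of all inputs at
once. We therefore divide the players into two teams and fix one team at a
time, while the other one is still dense.

\subsection{Noisy Sums Are Mixtures of Subcubes}

In this subsection let $0<\gamma\le\frac12$, and let $r\ge20$ be an even
integer with $r\,(21/20)^{1-r}\le\gamma/6$. We can take $r=O(\log(1/\gamma))$.
Put
\[
   \rho=1-\gamma,\qquad \lambda=1+\frac\gamma4,\qquad \kappa=\ln\lambda,
   \qquad \theta=1-\frac1r,\qquad p=\frac1\theta .
\]
Note that $\rho\lambda\le1$. For $\beta\in[0,1]$ let
$a_\pm(\beta)=\frac12\bigl((1+\beta)^\theta\pm(1-\beta)^\theta\bigr)$.
The decomposition rests on the following inequality.

\begin{lemma}\label{lem:scalar}
For all $\beta_1,\dots,\beta_r\in[0,1]$,
\[
   \prod_j a_+(\beta_j)-\rho\prod_j a_-(\beta_j)
   +\rho\lambda\prod_j\beta_j^{\theta}\le1 .
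\]
\end{lemma}

\begin{proof}
Let $y=\sum_j(1-\beta_j)$ and $\pi=\prod_j\beta_j$. We distinguish two
cases.

First let $y\ge2$, and let $\bar\beta=1-y/r$ be the mean of the $\beta_j$.
The binomial coefficients $\binom\theta m$ are negative for even $m\ge2$, so
$a_+(\beta)\le1-\theta\beta^2/(2r)$. Since $\theta\ge0.95$, this gives
\[
   \prod_j a_+(\beta_j)\le e^{-\theta\bar\beta^2/2}\le1-\bar\beta^2/3 .
\]
By the inequality of arithmetic and geometric means,
\[
   \pi^\theta\le\bar\beta^{\,r-1}\le\bar\beta^2e^{-y(r-3)/r}
   \le\bar\beta^2/3 .
\]
The claim follows because $a_-\ge0$ and $\rho\lambda\le1$.

Now let $y<2$, and put $\tau=(21/20)^{1-r}$. For $x\in[0,1]$ we have
\[
   x^\theta\le\tfrac{21}{20}x+\tau
   \qquad\text{and}\qquad
   1-x\le(1-x)^\theta\le1-\theta x .
\]
For the first inequality, distinguish whether $x\ge(21/20)^{-r}$. With
$x_j=(1-\beta_j)/2$ we have
$2^{1/r}a_\pm(\beta_j)=(1-x_j)^\theta\pm x_j^\theta$, and hence
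\[
   2^{1/r}a_+(\beta_j)\le1+\frac{x_j}{10}+\tau,
   \qquad
   2^{1/r}a_-(\beta_j)\ge\beta_j-\frac{x_j}{20}-\tau .
\]
Both $2^{1/r}a_-(\beta_j)$ and $\beta_j$ lie in $[0,1]$, and
$\sum_jx_j=y/2$. Multiplying over $j$ yields
\[
   2\prod_ja_+(\beta_j)\le e^{y/20+r\tau}\le1+\frac y{10}+2r\tau,
   \qquad
   2\prod_ja_-(\beta_j)\ge\pi-\frac y{40}-r\tau .
\]
By concavity, $\pi^\theta\le\pi+(1-\pi)/r\le\pi+y/20$. Furthermore
$\rho(\lambda-\frac12)\le\frac12-\frac\gamma4$ and
$\frac32r\tau\le\frac\gamma4$. Thus the left hand side in the lemma is at
most
\[
   \frac12+\Bigl(\frac12-\frac\gamma4\Bigr)\pi+\frac{9y}{80}+\frac\gamma4
   =1-\Bigl(\frac12-\frac\gamma4\Bigr)(1-\pi)+\frac{9y}{80}.
\]
Finally, $1-\pi\ge1-e^{-y}\ge y/3$ and $\frac12-\frac\gamma4\ge\frac38$. So
the subtracted term is at least $y/8\ge9y/80$.
\end{proof}

A \emph{subcube} $C\subseteq\bits^d$ is obtained by fixing some coordinates.
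Let $|C|$ be the number of fixed coordinates, and let $u_C$ be the density of
the uniform distribution on $C$.

\begin{lemma}\label{lem:subcubes}
For all nonnegative functions $Y_1,\dots,Y_r$ on $\bits^d$ there are weights
$w_C\ge0$ such that
\[
   T_\rho(Y_1*\dots*Y_r)=\sum_Cw_Cu_C
   \qquad\text{and}\qquad
   \sum_Cw_C\lambda^{|C|}\le\prod_j\|Y_j\|_p .
\]
\end{lemma}

\begin{proof}
We use induction on $d$. The claim is trivial for $d=0$, and also if some
$Y_j$ vanishes identically. So let $d\ge1$ and normalize to $\|Y_j\|_p=1$.
Let $\chi=(-1)^{x_1}$, and write $Y_j=E_j+\chi O_j$, where $E_j$ and $O_j$
are functions of the other $d-1$ coordinates. Then $|O_j|\le E_j$. Put
$G_j^\pm=E_j\pm|O_j|$, and let $O_j^+$ and $O_j^-$ be the positive and the
negative part of $O_j$. These four functions are nonnegative.

For a tuple $F=(F_1,\dots,F_r)$ of functions on $\bits^{d-1}$, let
$\Lambda(F)=T_\rho(F_1*\dots*F_r)$. The function that we have to decompose is
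$\Lambda(E)+\rho\chi\Lambda(O)$. For $\sigma\in\{+,-\}^r$, let
$G^\sigma=(G_j^{\sigma_j})_j$ and $O^\sigma=(O_j^{\sigma_j})_j$, and let
$[\sigma]$ be the product of the signs. Since $\Lambda$ is multilinear,
\begin{align*}
   2^{1-r}\sum_{[\sigma]=-1}\Lambda(G^\sigma)&=\Lambda(E)-\Lambda(|O|),\\
   \sum_\sigma(1+[\sigma]\chi)\,\Lambda(O^\sigma)
      &=\Lambda(|O|)+\chi\Lambda(O).
\end{align*}
Consequently
\[
   T_\rho(Y_1*\dots*Y_r)=(1-\rho)\Lambda(E)
   +\rho\,2^{1-r}\sum_{[\sigma]=-1}\Lambda(G^\sigma)
   +\rho\sum_\sigma(1+[\sigma]\chi)\,\Lambda(O^\sigma).
\]
Apply the induction hypothesis to every $\Lambda$ on the right.
Multiplication by $1\pm\chi$ turns a subcube density into one with a further
fixed coordinate. We obtain a nonnegative combination of subcube densities
for which $\sum_Cw_C\lambda^{|C|}$ is at most
\begin{equation}\label{eq:cost}
   (1-\rho)\prod_j\|E_j\|_p
   +\rho\,2^{1-r}\sum_{[\sigma]=-1}\prod_j\|G_j^{\sigma_j}\|_p
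   +\rho\lambda\prod_j\bigl(\|O_j^+\|_p+\|O_j^-\|_p\bigr).
\end{equation}

At every point, $G_j^+$ and $G_j^-$ are the larger and the smaller of the two
values of $Y_j$. Hence $\|G_j^\pm\|_p^p=1\pm\beta_j$ for some
$\beta_j\in[0,1]$. Equivalently,
$\|G_j^\pm\|_p=a_+(\beta_j)\pm a_-(\beta_j)$. So the middle term
of~\eqref{eq:cost} equals
$\rho\bigl(\prod_ja_+(\beta_j)-\prod_ja_-(\beta_j)\bigr)$, and the triangle
inequality gives $\|E_j\|_p\le a_+(\beta_j)$. Next,
\[
   (2|O_j|)^p=(G_j^+-G_j^-)^p\le(G_j^+)^p-(G_j^-)^p,
\]
and therefore $\|O_j\|_p^p\le2^{1-p}\beta_j$. Since $O_j^+$ and $O_j^-$ have
disjoint supports,
\[
   \|O_j^+\|_p+\|O_j^-\|_p\le2^{1-\theta}\|O_j\|_p\le\beta_j^\theta .
\]
By Lemma~\ref{lem:scalar}, the expression~\eqref{eq:cost} is at most $1$.
\end{proof}

\begin{lemma}\label{lem:contract}
Let $W$ be an $\omega$-dense density on $\bits^d$, where $0<\omega\le\kappa$.
Let $0\le Y\le e^L$ and $\E Y\le1$. Then
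$\|W*T_\rho Y^{*r}\|_\infty\le e^{L\omega/\kappa}$.
\end{lemma}

\begin{proof}
Write $T_\rho Y^{*r}=\sum_Cw_Cu_C$ as in Lemma~\ref{lem:subcubes}. Taking
expectations shows that $\sum_Cw_C\le1$. Since $\E Y^p\le e^{L(p-1)}$ and
$r(p-1)/p=1$, we also have
$\sum_Cw_Ce^{\kappa|C|}\le\|Y\|_p^r\le e^L$. Every value of $W*u_C$ is a
value of the marginal of $W$ on the fixed coordinates of $C$, so it is at
most $e^{\omega|C|}$. By H\"older's inequality,
\[
   \|W*T_\rho Y^{*r}\|_\infty\le\sum_Cw_Ce^{\omega|C|}
   \le\Bigl(\sum_Cw_Ce^{\kappa|C|}\Bigr)^{\omega/\kappa}
   \le e^{L\omega/\kappa}.\qedhere
\]
\end{proof}

\subsection{Dense Inputs Hide the Gadget Values}

Let $J\ge3$ be an integer. From here on we use the parameters of the previous
subsection for $\gamma=(1-\rho_h)/(2Jb)$, and we put
\[
   t=rJ+2=O_h(J\log J).
\]
By Bernoulli's inequality, $\rho^{Jb}\ge\rho_h$. A vector $\xi\in B^U$ has at
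least $|\xi|/b$ nonzero blocks. So~\eqref{eq:bias} implies, for every
$z\in\bits^U$,
\begin{equation}\label{eq:decay}
   |\widehat{\varphi_z}(\xi)|\le\rho^{J|\xi|}.
\end{equation}

\begin{lemma}\label{lem:flat}
Let $0<\eta\le\kappa$ and $D\ge1$, and suppose that
\[
   \zeta:=6\sqrt{tD(\eta/\kappa)^J}\le1 .
\]
To every $\eta$-dense density $A$ on $B^U$ with $\Delta(A)\le D$ we can assign
a \emph{truncation} $\tilde A$, with $0\le\tilde A\le A$ and
$\E\tilde A\ge1-\zeta$, so that the following holds. For any $t$ such
densities $A_1,\dots,A_t$, every $z\in\bits^U$, and every $v\in B^U$,
\[
   \Bigl|\E_{x_1,\dots,x_t}\Bigl[\varphi_z(v\oplus x_1\oplus\dots\oplus x_t)
   \prod_j\tilde A_j(x_j)\Bigr]-1\Bigr|\le\zeta .
\]
\end{lemma}

\begin{proof}
Let $s=\sqrt{2tD(\eta/\kappa)^J}$ and $L=2tD/s$. Then $4s\le\zeta$ and
$L(\eta/\kappa)^J=s$. Let $\tilde A$ equal $A$ where $A\le e^L$, and $0$
elsewhere. By Lemma~\ref{lem:info}(c), $\E\tilde A\ge1-s/t$.

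View $A$ as an $\eta$-dense density on single bits
(Observation~\ref{obs:dense}). Define $W_0=A$ and
$W_i=W_{i-1}*T_\rho A^{*r}$. We claim that $W_i$ is $\omega_i$-dense for
$\omega_i=\eta(\eta/\kappa)^i$. This is clear for $i=0$. For $i\ge1$ and a
set $S$ of bits we have
\[
   (W_i)_S=(W_{i-1})_S*T_\rho(A_S)^{*r}
   \qquad\text{and}\qquad A_S\le e^{\eta|S|}.
\]
So Lemma~\ref{lem:contract}, applied on $\bits^S$, gives
$(W_i)_S\le e^{\eta|S|\omega_{i-1}/\kappa}=e^{\omega_i|S|}$. This proves the
claim.

Now apply Lemma~\ref{lem:contract} once more, to $W_{J-1}$ and $\tilde A$.
Since $\tilde A\le A$ and $t=rJ+2$,
\[
   \sum_\xi\rho^{J|\xi|}\widehat{\tilde A}(\xi)^t
   =(T_\rho^J\tilde A^{*t})(0)
   \le\|A*W_{J-1}*T_\rho\tilde A^{*r}\|_\infty
   \le e^{L(\eta/\kappa)^J}=e^s .
\]
The term for $\xi=0$ is at least $1-s$, and $t$ is even. Hence
\begin{equation}\label{eq:moment}
   \sum_{\xi\ne0}\rho^{J|\xi|}\bigl|\widehat{\tilde A}(\xi)\bigr|^t
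   \le e^s-1+s\le3s .
\end{equation}
The expectation in the lemma equals
\[
   \sum_\xi(-1)^{\xi\cdot v}\,\widehat{\varphi_z}(\xi)
   \prod_j\widehat{\tilde A_j}(\xi).
\]
Its term for $\xi=0$ lies in $[1-s,1]$. By~\eqref{eq:decay}, H\"older's
inequality, and~\eqref{eq:moment}, the other terms contribute at most $3s$ in
absolute value.
\end{proof}

For fixed $t$, a polynomially small $\eta$ is unavoidable in this lemma. Take
$h=\MAJ_3$, and let all bits be independent and equal to $0$ with probability
$(1+\beta)/2$. These sources are $3\beta$-dense and have deficiency at most
$3|U|\beta^2$. For $z=\mathbf 1$ and $v=\mathbf 0$, the expectation is
$(1-\Theta(\beta^t))^{|U|}$ even before truncation. This is where our method
loses in the exponent.

\subsection{The Simulation}

\begin{proof}[Proof of Theorem~\ref{thm:main-2}]
Choose the largest $J$ with $2t+2\le k$. If $c_h$ is large enough, then
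$J\ge3$ and $5/(J-2)\le c_h(\log k)/k$. We may assume that $k=2t+2$.
Otherwise the last of $2t+2$ players privately splits his input into uniform
XOR-shares and also plays the surplus players. This preserves the
distribution of the transcript under $\mu_z$ and does not increase the
information cost. We divide the players into two teams of size $t+1$ and set
\[
   D=\frac{2(2K+1)}{\eps},\qquad
   \eta=\kappa\Bigl(\frac{\kappa}{24\sqrt t\,(\ell+D)^{5/2}}\Bigr)^{2/(J-2)},
   \qquad N=\ell+\frac D\eta .
\]
Then $\eta\le\kappa<1$ and $N\le(\ell+D)/\eta$. It follows that the number
$\zeta$ of Lemma~\ref{lem:flat} satisfies $4\zeta DN\le1$. In particular,
\begin{equation}\label{eq:zeta}
   \zeta\le\frac1{10}
   \qquad\text{and}\qquad
   (1-\zeta)^{2N+1}\ge1-\frac\eps2\ge\frac12 .
\end{equation}
Our decision tree will have depth at most
$D/\eta=O((K+1)(K+\ell)^{5/(J-2)})$, as required.

\medskip\noindent\emph{The extended protocol.}
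We add announcements to $P$ that do not influence its messages. A
\emph{history} $H$ lists the messages and announcements up to the end of some
move. Let $\Pr_*$ refer to independent uniform inputs, and let $\Pr_z$ refer
to $\mu_z$. Each history determines a set of \emph{fixed} blocks for each
team, $F_1$ and $F_2$, which are initially empty. We maintain the following
invariant.
\begin{quote}
One of $F_1,F_2$ contains the other. Under $\Pr_*$ and given $H$, the inputs
are independent. The input of player $j$ is constant on the fixed blocks of
his team, and its density $A_j$ on the remaining blocks is $\eta$-dense.
\end{quote}
Call $H$ \emph{balanced} if $F_1=F_2$. There are two kinds of moves.
\begin{itemize}
\item \emph{Message move.} If $H$ is balanced and $P$ has not ended, the next
  message of $P$ is sent. The speaker's team is the moving team.
\item \emph{Catch-up move.} If $H$ is not balanced, the team with the smaller
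  fixed set moves. Its members announce their values on the difference $S$ of
  the two sets, and $S$ is added to their fixed set.
\end{itemize}
In both cases the inputs remain independent under $\Pr_*$. The move ends with
a \emph{restoration}. By Lemma~\ref{lem:restore}, write the current
distribution $Q$ of the moving team's inputs as a mixture
$\sum_e\alpha_eQ_e$ of pieces. If the team holds $\mathbf x$, the label $e$
is announced with probability $\alpha_eQ_e(\mathbf x)/Q(\mathbf x)$. The
blocks fixed by that piece are added to the team's fixed set. Under $\Pr_*$
the label $e$ has probability $\alpha_e$ and the new distribution is $Q_e$,
so the invariant holds again. The label depends on the inputs of a whole
team. This is harmless, since it is used only in the analysis.

The process stops when $H$ is balanced and $P$ has ended. It is finite,
because every catch-up move directly follows a move that enlarged
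$F_1\cup F_2$. Its rules do not depend on $z$. Define the potential
\[
   \Phi(H)=\eta\,|F_1\cup F_2|+\sum_{j=1}^k\Delta(A_j).
\]

\medskip\noindent\emph{The decision tree.}
The tree samples a history move by move. After each move it aborts if
$\Phi>D$. Otherwise it queries all new bits $z_i$ with $i\in F_1\cup F_2$.
So it makes at most $D/\eta$ queries and at most $N$ moves. When the process
stops, the tree outputs the messages of $P$.

Messages and labels are drawn with their conditional probabilities under
$\Pr_*$. Only the values announced in a catch-up move are drawn differently.
In such a move, $z_S$ has already been queried, and the XOR $v\in B^S$ of the
other team's values on $S$ is known. For each member $j$ of the moving team,
the marginal $(A_j)_S$ is $\eta$-dense and has deficiency at most $D$. Let
$\tilde A_j$ be its truncation. The tree draws the $t+1$ values $y_j\in B^S$
from the density
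\begin{equation}\label{eq:catchup}
   \frac1\Gamma\;\varphi_{z_S}\Bigl(v\oplus\bigoplus_jy_j\Bigr)
   \prod_j\tilde A_j(y_j),
\end{equation}
where $\Gamma$ is the normalizing constant. Fix one $y_j$ and apply
Lemma~\ref{lem:flat} to the other $t$ members. This shows that
$\Gamma\ge(1-\zeta)^2$. It also shows that the marginal density of $y_j$
under~\eqref{eq:catchup} is at most
\begin{equation}\label{eq:marginal}
   \frac{1+\zeta}{(1-\zeta)^2}\,(A_j)_S\le(1+4\zeta)\,(A_j)_S .
\end{equation}

\medskip\noindent\emph{Comparison with the true distribution.}
Fix $z\in Z$, and let $q(H)$ be the probability that the tree reaches $H$.
For $i\in F_1\cap F_2$, the XOR $s_i$ of all inputs on block $i$ is
determined by $H$. Put
\[
   w(H)=\Pr\nolimits_*\{H\}\prod_{i\in F_1\cap F_2}\varphi_{z_i}(s_i).
\]
Initially $q=w=1$. A message move leaves $F_1\cap F_2$ unchanged, so it
multiplies $q$ and $w$ by the same factor. A catch-up move adds exactly $S$
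to $F_1\cap F_2$. By~\eqref{eq:catchup}, it multiplies $q$ by at most
$1/\Gamma$ times the factor for $w$. Therefore
$(1-\zeta)^{2N}q(H)\le w(H)$.

Now let $H$ be balanced with $\Phi(H)\le D$, and let $U$ be the set of blocks
that are not fixed. For every player $j$ and every possible value $x$ of his
input, the definition of $\mu_z$ gives
\[
   \Pr\nolimits_z\{H,X_j=x\}
   =w(H)\,\Pr\nolimits_*\{X_j=x\mid H\}\,
   \E_*\Bigl[\varphi_{z_U}\Bigl(\bigoplus_i(X_i)_U\Bigr)
   \Bigm|H,X_j=x\Bigr].
\]
Choose $t$ players other than $j$ and condition on the inputs of all the
remaining players. Since $A_i\ge\tilde A_i$, Lemma~\ref{lem:flat} shows that
the last expectation is at least $1-\zeta$. Together with~\eqref{eq:zeta} we
obtain
\begin{equation}\label{eq:dominate}
   \Bigl(1-\frac\eps2\Bigr)\,q(H)\,\Pr\nolimits_*\{X_j=x\mid H\}
   \le\Pr\nolimits_z\{H,X_j=x\}.
\end{equation}

\medskip\noindent\emph{The probability of aborting.}
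We bound the expected increase of $\Phi$ in a run of the tree. By
Lemma~\ref{lem:restore}, restorations do not increase $\Phi$ in expectation.
By~\eqref{eq:marginal} and Lemma~\ref{lem:info}(a), announcing the values in
a catch-up move increases $\Phi$ by at most $4\zeta D$ in expectation. All
catch-up moves together thus contribute at most $4\zeta DN\le1$.

Consider a message move at a history $H$ with speaker $j$. Let $\nu_{H,x}$ be
the distribution of the message when $X_j=x$. Let $\nu_H$ be its distribution
under $\mu_z$, given only the earlier messages of $P$. By
Lemma~\ref{lem:info}(b), the messages contribute at most
\[
   \sum_H\sum_xq(H)\,\Pr\nolimits_*\{X_j=x\mid H\}\,
   \KL(\nu_{H,x}\,\|\,\nu_H),
\]
where $H$ ranges over the histories at which the tree makes a message move.
All terms are nonnegative. By~\eqref{eq:dominate} and the chain rule, the sum
is at most
\[
   2\sum_H\sum_x\Pr\nolimits_z\{H,X_j=x\}\,\KL(\nu_{H,x}\,\|\,\nu_H)
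   \le2\sum_i\II(\mathbf X:M_i\mid M_1,\dots,M_{i-1})
   \le2K .
\]
Since $\Phi$ starts at $0$, its final value has expectation at most $2K+1$.
By Markov's inequality, the tree aborts with probability at most
$(2K+1)/D=\eps/2$.

\medskip\noindent\emph{The output distribution.}
A run that does not abort ends in a balanced history with $\Phi\le D$. Sum
\eqref{eq:dominate} over $x$ and over all such final histories with the same
messages. This shows that the probability of each transcript under $\mu_z$ is
at least $1-\eps/2$ times the probability that the tree outputs it. Hence the
total variation distance is at most $1-(1-\eps/2)^2\le\eps$.
\end{proof}

\subsection{Simple Consequences for Other Gadgets and for Data Streams}

The lower bound transfers by direct reductions.

\begin{corollary}
For every $\delta>0$ there are constants $k$ and $m$ such that the following
statements hold for every partial Boolean function $f$ on $n$ bits, with
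error $1/3$ throughout.
\begin{enumerate}
\item[(a)] There is a $3k$-party gadget $g$, independent of $f$, with one bit
  per player and $\Rcc(f\circ g)=\Omega(\Rdt(f)^{1-\delta})$.
\item[(b)] The same bound holds for the gadget that tests whether $k$ subsets
  of an $m$-element set have a common element, even under the promise that
  they have at most one.
\item[(c)] Suppose that a vector in $\bits^{3n}$, initially zero, is given by
  a stream of bit flips in which every bit is flipped at most $k$ times. For
  a randomized algorithm that computes $f\circ\MAJ_3$ of this vector, the
  product of passes and space is $\Omega(\Rdt(f)^{1-\delta})$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main-1} with $h=\MAJ_3$, with $\eps=1/3$ and
$\eps'=2/5$, and with $k$ large enough. Then reduce the error of the tree by
repetition. For (a), split every player into three players. This can only
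increase the communication complexity. For (b), take the universe
$g_{h,k}^{-1}(1)$, and let player $j$ hold the tuples whose $j$th entry is
$x_j$. For (c), let player $j$ feed the flips given by $x_j$ to the algorithm
and then write its memory on the blackboard, once in each pass.
\end{proof}

\end{document}
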